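\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frf}{\mathfrak{f}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\frL}{\mathfrak{L}}
\newcommand{\frM}{\mathfrak{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
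\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\Hgr}{\mathfrak{H}^{\mathrm{gr}}}
\newcommand{\Hrat}{\mathfrak{H}^{\mathrm{rat}}}
\newcommand{\Wa}{W_{\mathrm{aff}}}
\newcommand{\Gnu}{\GG_m(\nu)}
\newcommand{\upH}{\mathrm{H}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\rat}{\mathrm{rat}}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ep}{\epsilon}
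\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Affine Springer fibers and generic degrees]{Homogeneous affine Springer fibers, rational Cherednik algebras and generic degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a quasi-split almost simple group over $\CC((t))$. For every admissible slope $\nu>0$, we show that the tautological ring of a homogeneous affine Springer fiber of slope $\nu$ gives the irreducible spherical module of the rational Cherednik algebra. For elliptic $\nu$ we construct the Cherednik algebra action on the whole stable cohomology, proving a conjecture of Oblomkov and Yun. We then determine this module. It is semisimple, and its virtual character is the sum of the standard modules weighted by the generic degrees at $e^{2\pi i\nu}$, as conjectured by Trinh. The proof matches Euler characteristics of graded Slodowy slices with formal degrees of discrete series of a $p$-adic group.
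\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Cherednik algebras and affine Springer fibers}
Category $\cO$ for the rational Cherednik algebra of a Weyl group $W$ has standard modules $\frM_\nu(\chi)$ and simple modules $\frL_\nu(\chi)$, indexed by $\chi\in\Irr(W)$ \cite{GGOR}. Varagnolo and Vasserot \cite{VV} used homogeneous affine Springer fibers to decide when the spherical module $\frL_\nu(\triv)$ is finite-dimensional. Oblomkov and Yun \cite{OY} then realized the action of the rational algebra geometrically. For a \emph{split} group and an \emph{elliptic} slope, they made it act on the associated graded of a perverse filtration on the stable cohomology, and they identified the monodromy invariants with $\frL_\nu(\triv)$ \cite[Theorem 8.2.3]{OY}. They conjectured the same for quasi-split groups, where the algebra has unequal parameters \cite[Conjecture 8.2.5]{OY}.

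The monodromy invariants are in general only a part of the stable cohomology. For split groups, Trinh \cite{Tr} conjectured a formula for the virtual character of the whole module, in terms of the degrees of unipotent characters of a finite reductive group (see \cite[(1.1)]{TX}). Trinh and Xue \cite[Conjecture 2]{TX} extended the formula to quasi-split groups, assuming the conjecture of Oblomkov and Yun, and refined it to include the monodromy.

More is known about the graded Cherednik algebra. Its simple integrable modules are classified by perverse sheaves on cyclically graded Lie algebras \cite{Va,LY,Liu}. Liu, Tsai, Vilonen and Xue \cite{LTVX} showed that all finite-dimensional ones with the appropriate weights occur in the cohomology of an elliptic affine Springer fiber. Recently Yun \cite{Y2} constructed perverse filtrations for non-homogeneous elements of split groups, and Boixeda Alvarez, Hameister and Ma \cite{BHM} computed the bigraded characters for $\mathrm{GL}_N$ at all positive slopes.

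In this paper we remove both hypotheses, split and elliptic, from the realization of $\frL_\nu(\triv)$. We also prove the conjecture of Oblomkov and Yun, and we prove Trinh's formula for all quasi-split groups. The character formula is proved for elliptic slopes, as it was conjectured. We do not prove its monodromy-equivariant refinement in \cite{TX}.

\subsection{Main results}
Cohomology has complex coefficients. Let $\GG$ be a simply-connected almost simple group over $\CC$, let $\theta$ be a pinned automorphism of order $e$, and let $G$ be the corresponding quasi-split group over $F=\CC((t))$. Let $\WW$ be the Weyl group of $\GG$. The relative Weyl group $W=\WW^\theta$ acts on a space $\fra$ of dimension $r$, and the affine Weyl group is $\Wa=\Lambda\rtimes W$. Simple connectedness is no restriction, since the objects in \cite[Conjecture 8.2.5]{OY} do not change under isogeny \cite[\S8.5]{OY}.

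\subsubsection{Homogeneous affine Springer fibers}
Fix a rational number $\nu>0$ and put $\zeta=e^{2\pi i\nu}$. The slope $\nu$ is \emph{admissible} if some $w_\nu\in\WW\theta$ has a regular eigenvector with eigenvalue $\zeta$. It is \emph{elliptic} if moreover $w_\nu$ has no nonzero fixed vector. Let $a$ be a regular semisimple homogeneous class of slope $\nu$ and let $\Sp_a\subset\Fl$ be its affine Springer fiber. It carries actions of a torus $\Gnu$ and of a diagonalizable group $S$, and a braid group $B$ acts by monodromy as $a$ varies. We write $\upH_{\ep=1}$ for $\Gnu$-equivariant cohomology with the parameter $\ep$ specialized to $1$. The graded and rational Cherednik algebras with parameter $\nu$, specialized in the same way, are denoted by $\Hgr$ and $\Hrat$.

\subsubsection{The tautological ring}
Chern classes identify $\upH_{\ep=1}(\Fl)$ with $\Sym(\fra^*)$. Let $R_a$ be its image in the cohomology of the fixed locus $\Sp_a^{\Gnu}$, and let $C$ be the \emph{Chern filtration} of $R_a$ by polynomial degree. If $\nu$ is elliptic, then $\cE=\upH_{\ep=1}(\Sp_a)$ is finite-dimensional and $R_a=\cE^{S\rtimes B}$ \cite[Theorem 5.5.1]{OY}. In that case $\cE^S$ is called the \emph{stable part}.

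\begin{theorem}\label{th:A}
For every admissible slope $\nu>0$, the $\Hgr$-module $R_a$ is simple, and $\Gr^C R_a\cong\frL_\nu(\triv)$ as an $\Hrat$-module.
\end{theorem}

\begin{theorem}\label{th:B}
Let $\nu>0$ be elliptic.
\begin{enumerate}
\item $\cE^S$ is the largest subspace of $\cE$ on which $\Lambda$ acts unipotently.
\item The Hitchin fibration defines a $B$-stable perverse filtration $P$ on $\upH^*_{\Gnu}(\Sp_a)^S$, which extends the Chern filtration on the $B$-invariants. The bigraded rational Cherednik algebra acts on $\Gr^P$. This action commutes with $B$ and extends the action on $\Gr^C$.
\item As an $\Hrat\times B$-module,
\[
\Gr^P\cE^S\cong\bigoplus_D\frL_D\otimes D,
\]
where $D$ runs over the irreducible representations of $B$ occurring in $\cE^S$. The $\frL_D$ are simple and pairwise non-isomorphic, and $\frL_D=\frL_\nu(\triv)$ for trivial $D$. Each $D$ occurs only in even or only in odd cohomological degrees.
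\end{enumerate}
\end{theorem}

Theorems \ref{th:A} and \ref{th:B}(2) contain \cite[Conjecture 8.2.5]{OY}. The isomorphism class in (3) does not depend on the choice of filtration (Lemma \ref{l:good}), so for split $G$ it is that of the module constructed in \cite{OY}.

\subsubsection{Generic degrees}
For $\chi\in\Irr(W)$, let $\Deg_\chi(q)$ be the degree of the corresponding unipotent principal series character of the finite group of type $(\GG,\theta)$ over $\FF_q$. It is a polynomial in $q$, and $\Deg_{\triv}=1$. Let $\cE^{S,+}$ and $\cE^{S,-}$ be the even and odd parts of $\cE^S$.

\begin{theorem}\label{th:C}
Let $\nu>0$ be elliptic. In the Grothendieck group of category $\cO$,
\[
[\Gr^P\cE^{S,+}]-[\Gr^P\cE^{S,-}]=\sum_{\chi\in\Irr(W)}\Deg_\chi(\zeta)\,[\frM_\nu(\chi)].
\]
\end{theorem}

By Theorem \ref{th:B}(3) there is no cancellation on the left. So the formula determines the module itself. For a reflection $s\in W$, let $c_s$ be the number of positive roots of $\GG$ that vanish on $\fra^s$, and let $N_\chi$ be the scalar by which $\sum_sc_ss$ acts on $\chi$.

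\begin{cor}\label{c:D}
Let $\nu>0$ be elliptic. A simple module $\frL$ in category $\cO$ occurs in the semisimple module $\Gr^P\cE^S$ with multiplicity $\bigl|\sum_\chi\Deg_\chi(\zeta)[\frM_\nu(\chi):\frL]\bigr|$. Moreover,
\begin{equation}\label{eq:euler}
\sum_i(-1)^i\dim\upH^i(\Sp_a)^S=\frac{\nu^r}{r!}\sum_{\chi\in\Irr(W)}\Deg_\chi(\zeta)\,\chi(1)\,N_\chi^{\,r}.
\end{equation}
\end{cor}

\subsection{Organization of the paper}
Part 1 is algebraic. After the preliminaries in \S\ref{s:prelim}, we show in \S\ref{s:alg} that the class of a finite-dimensional $\Hrat$-module is determined by the traces of elliptic elements of $W$. In \S\ref{s:deg} we express generic degrees through adjoint $\gamma$-factors and find the leading term at $q=\zeta$. Here we use the Hiraga--Ichino--Ikeda formula \cite{HII}, proved for unipotent representations by Feng, Opdam and Solleveld \cite{FOS}. The link between formal degrees and generic degrees goes back to Reeder \cite{Re}; see also \cite{CO}.

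Part 2 is geometric. In \S\ref{s:slice} we compute the trace of every elliptic element of $\Wa$ on the whole of $\upH^*(\Sp_a)$, by finding the Euler characteristics of graded Slodowy slices. This is the main new step. In \S\ref{s:Hit} we study the Hitchin fibration of \cite{OY}. The comparison of $\Lambda$ with $S$ follows ideas of Ng\^o \cite{Ngo} and Yun \cite{Y1}. We replace Ng\^o's support theorem by the smoothness of a residue map, in the spirit of \cite{BBMY}.

Part 3 proves the main theorems. The double centralizer property in \S\ref{s:Hgr} is a form of the theorem of Vasserot \cite{Va} and Liu \cite{Liu}. We include a proof, by the method of \cite{CG}, for the action defined in \cite{OY}. The rational algebra is treated in \S\ref{s:Hrat}, and \S\ref{s:ex} gives examples.

\part{Algebra}

\section{Preliminaries}\label{s:prelim}

\subsection{The apartment}
Let $\TT$ be the maximal torus of the pinning, $\frt=\Lie\TT$ and $\frg=\Lie\GG$. Then $\fra=\frt^\theta$, and $\Lambda$ is the image of $X_*(\TT)$ in $\fra$ under averaging over $\theta$. The apartment of $G$ is $\fra_\RR$. Its fundamental alcove is $A_0$, with simple affine roots $\alpha_0,\dots,\alpha_r$. An element of $W$ or $\Wa$ is \emph{elliptic} if its linear part has no nonzero fixed vector in $\fra$.

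For a rational point $x\in\fra_\RR$ put $\sigma_x=\exp(2\pi ix)\theta\in\GG\theta$. Two elements $\sigma_x,\sigma_y$ are $\GG$-conjugate if and only if $y\in\Wa x$. The group $G_x=\GG^{\sigma_x}$ is connected, its Weyl group is the stabilizer $W_x\subset\Wa$, and it is semisimple exactly when $x$ is a vertex. We also regard $W_x$ as a subgroup of $W$. Setting $t^{1/e}=1$ identifies $G_x$ with the Levi factor of the parahoric $\bP_x$. It identifies the Moy--Prasad piece of degree $j$ at $x$ with the $e^{2\pi ij}$-eigenspace of $\sigma_x$ in $\frg$.

\subsection{Slopes}\label{ss:slopes}
Let $\nu>0$ be admissible. Put $x_\nu=\nu\rho^\vee$, $L=G_{x_\nu}$, $\frl=\Lie L$ and $W_\nu=W_{x_\nu}$. Let $V\subset\frg$ be the $\zeta$-eigenspace of $\sigma_{x_\nu}$. We recall some facts from \cite[\S3]{OY}. The quotient $\frc_\nu=V\git L$ is an affine space. Its dimension $k$ is the dimension of the $\zeta$-eigenspace of $w_\nu$; let $d_1,\dots,d_k$ be the degrees of its coordinates. The class $a$ is a point of $\frc_\nu^{\rs}$, and the fiber of $V\to\frc_\nu$ over $a$ is the orbit of the Kostant representative $\gamma$. The stabilizer of $\gamma$ in $L$ is $S\cong\TT^{w_\nu}$, and $B=\pi_1(\frc_\nu^{\rs},a)$. The $L$-equivariant fundamental group of $V^{\rs}$ is $\Pi=\pi_0(S)\rtimes B$. If $\nu$ is elliptic, then $S$ is finite and $k=\dim V-\dim L$.

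By Springer \cite[\S6]{Sp}, $k$ is the largest dimension of a $\zeta$-eigenspace of an element of $\WW\theta$, and the elements attaining it are the $\WW$-conjugates of $w_\nu$.

\begin{lemma}\label{l:pole}
Let $\nu$ be elliptic and let $s\in\GG\theta$ have finite order. Then
\[
p(s):=\dim\ker(s-\zeta\mid\frg)-\dim\ker(s-1\mid\frg)\le k,
\]
with equality if and only if $s$ is $\GG$-conjugate to $\sigma_{x_\nu}$.
\end{lemma}
\begin{proof}
Let $\mathfrak s$ be a Cartan subspace of $\ker(s-\zeta)$. By Vinberg \cite{Vi}, the quotient $\ker(s-\zeta)\git\GG^s$ has dimension $\dim\mathfrak s$, and each fiber is a finite union of orbits. Hence $p(s)\le\dim\mathfrak s$. The centralizer of $\mathfrak s$ has an $s$-stable Cartan subalgebra, which contains $\mathfrak s$ and on which $s$ acts by an element of $\WW\theta$. So $\dim\mathfrak s\le k$. If equality holds, $s$ is conjugate to a lift of $w_\nu$. All such lifts are $\TT$-conjugate, because $(1-w_\nu)\TT=\TT$. Finally, $p(\sigma_{x_\nu})=k$.
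\end{proof}

\subsection{Hessenberg varieties}\label{ss:Hess}
For a facet $\frf$ of the apartment put $L_\frf=L\cap\bP_\frf$ and $V_\frf=V\cap\Lie\bP_\frf$. Let $\Hess_\frf$ be the fiber over $\gamma$ of the proper map
\[
\widetilde V_\frf=L\times^{L_\frf}V_\frf\longrightarrow V.
\]
This map is smooth over $V^{\rs}$ and depends only on the $W_\nu$-orbit of $\frf$. The $\Gnu$-fixed locus of the affine Springer fiber of a given parahoric type is the disjoint union of the $\Hess_\frf$, over the $W_\nu$-orbits of facets of that type \cite[Theorem 5.4.2]{OY}.

For an alcove $A$ put $\cE_A=\upH^*(\Hess_A)$. This is a semisimple $\Pi$-module \cite[Corollary 5.4.5]{OY}. Put
\[
\cE=\bigoplus_A\cE_A,\qquad \widehat\cE=\prod_A\cE_A,
\]
with $A$ running over the $W_\nu$-orbits of alcoves. By localization, $\cE$ is the compactly supported version of $\upH_{\ep=1}(\Sp_a)$. It carries an action of $\Hgr$ commuting with $\Pi$ \cite[Corollary 7.1.6]{OY}. If $\nu$ is elliptic, then $\Sp_a$ is projective with pure cohomology. In that case $\cE=\widehat\cE=\upH_{\ep=1}(\Sp_a)$, and $\upH^*(\Sp_a)$ is the associated graded of an $S\times\Wa$-stable filtration on $\cE$. We write $\str$ for the trace on the even part minus the trace on the odd part.

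\section{Graded and rational Cherednik algebras}\label{s:alg}

\subsection{The two algebras}
The algebra $\Hgr=\Sym(\fra^*)\otimes\CC[\Wa]$ has the relations
\begin{equation}\label{eq:gr}
s_i\xi-{}^{s_i}\xi\,s_i=\nu\langle\xi,\alpha_i^\vee\rangle\qquad(0\le i\le r),
\end{equation}
where $\xi\in\fra^*$ is viewed as an affine function on the apartment.\footnote{The parameter in this relation is written $-\nu$ in \cite{OY}. We use the sign given by the formula for $s_i$ in Lemma \ref{l:psi}, with $\xi$ acting at the base point of $\Fl$ by $\xi(x_\nu)$. The rational algebra \eqref{eq:rat} is exactly that of \cite{OY}.} The translations $t_\lambda$, $\lambda\in\Lambda$, are normalized by ${}^{t_\lambda}\xi=\xi+\langle\xi,\lambda\rangle$. The algebra $\Hrat=\Sym(\fra^*)\otimes\CC[W]\otimes\Sym(\fra)$ has the relations
\begin{equation}\label{eq:rat}
[\eta,\xi]=\langle\xi,\eta\rangle-\nu\sum_sc_s\langle\xi,\alpha_s^\vee\rangle\langle\alpha_s,\eta\rangle s\qquad(\eta\in\fra,\ \xi\in\fra^*),
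\end{equation}
where $s$ runs over the reflections of $W$. With dual bases $\xi_i,\eta_i$, the Euler element is $\bh=\sum\xi_i\eta_i+\frac r2-\nu\sum c_ss$. It acts on $\Sym^j(\fra^*)\otimes\chi\subset\frM_\nu(\chi)$ by $j+\frac r2-\nu N_\chi$.

We use Cherednik's comparison of completions (see \cite{BEG,Et,BL}). The completion of $\Hgr$ along the augmentation ideal of $\CC[\Lambda]$ is isomorphic to the completion of $\Hrat$ along $\fra$. The isomorphism is the identity on $W$, sends $t_\lambda$ to $\exp(\lambda)$, and sends $\xi$ into $\xi+\widehat{\Sym}(\fra)\rtimes W$. It holds for arbitrary parameters, because trigonometric and rational Dunkl operators differ by terms that are regular at the origin. Thus we have an equivalence $M\mapsto M^{\rat}$ from $\Hgr$-modules on which $\Lambda$ acts locally unipotently to $\Hrat$-modules on which $\fra$ acts locally nilpotently. It does not change the underlying $W$-module.

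\subsection{Filtrations and characters}

\begin{lemma}\label{l:class}
Let $M$ be a virtual finite-dimensional $\Hrat$-module, with $[M]=\sum_\chi a_\chi[\frM_\nu(\chi)]$. Then $\sum_\chi a_\chi\chi(w)=\det(1-w\mid\fra)\tr(w\mid M)$ for all $w\in W$.
\end{lemma}
\begin{proof}
We have $\det(1-zw)\tr(wz^{\bh}\mid M)=\sum a_\chi\chi(w)z^{r/2-\nu N_\chi}$. Put $z=1$.
\end{proof}

Call an increasing filtration on an $\Hgr$-module \emph{good} if it is bounded below and exhaustive, $W$ preserves it, each $t_\lambda-1$ lowers it by one, and $\fra^*$ raises it by at most one. The symbols of $W$, $t_\lambda-1$ and $\xi$ then define an action of $\Hrat$ on $\Gr M$ \cite[Proposition 4.3.1]{OY}. By the form of the isomorphism above, this action is the associated graded of $M^{\rat}$.

\begin{lemma}\label{l:good}
Let $M$ be a finite-dimensional simple $\Hgr$-module with a good filtration. Then $\Gr M\cong M^{\rat}$, and any two good filtrations on $M$ differ by a shift of indices.
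\end{lemma}
\begin{proof}
The modules $\Gr M$ and $M^{\rat}$ have the same $W$-character. By Lemma \ref{l:class} they have the same class, and $M^{\rat}$ is simple, so they are isomorphic. The operator acting on $\Gr_iM$ by $\bh-i$ commutes with $\Hrat$, hence is a scalar $c$. So the $i$-th step of the filtration is the sum of the generalized eigenspaces of $\bh$ on $M^{\rat}$ with eigenvalue in $c+\ZZ_{\le i}$.
\end{proof}

\subsection{The polynomial representation}\label{ss:pol}
Let $\Sym(\fra^*)$ be the $\Hgr$-module induced from the trivial representation of $\Wa$. Its degree filtration is good. The vector $1$ generates an isomorphism $\frM_\nu(\triv)\cong\Sym(\fra^*)^{\rat}$, which matches the two degree filtrations.

\begin{lemma}\label{l:eval}
Every element of a proper $\Hgr$-submodule of $\Sym(\fra^*)$ vanishes at $x_\nu$.
\end{lemma}
\begin{proof}
By \eqref{eq:gr}, $s_if={}^{s_i}f+\nu(f-{}^{s_i}f)/\alpha_i$. Since $\alpha_i(x_\nu)=\nu$ for $i\ne0$, evaluation at $x_\nu$ is invariant under this action of $W$. Let $\lambda_i$ be a basis of $\Lambda$ and $\xi_i$ the dual basis. Put
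\[
\Theta=\frac1{|W|}\sum_{w\in W}w\sum_i\bigl(\xi_i-\xi_i(x_\nu)\bigr)(t_{\lambda_i}-1)\in\Hgr.
\]
Then $(\Theta f)(x_\nu)=0$ for all $f$. The operator $\Theta$ preserves the degree filtration, and it acts by $j$ on the $W$-invariants in $\Gr_j$.

Suppose a submodule contains $f$ of degree $\le l$ with $f(x_\nu)\neq0$. After averaging, $f$ is $W$-invariant. Then $\prod_{j=1}^l(1-\Theta/j)f$ is a constant, equal to $f(x_\nu)$. So the submodule is not proper.
\end{proof}

\section{Generic degrees and adjoint $\gamma$-factors}\label{s:deg}

\subsection{Formal degrees}
A \emph{discrete pair} $(x,n)$ consists of a vertex $x$ of $A_0$ and a distinguished nilpotent element $n\in\Lie G_x$, taken up to conjugacy. Complete $n$ to an $\mathfrak{sl}_2$-triple $(n,2h,n^-)$ in $\Lie G_x$ with $h\in\fra$. The centralizer $Z_{x,n}$ of the triple in $G_x$ is finite. Let $\cB_n$ be the Springer fiber of $n$ for $G_x$. Let $Q_n$ be the character of $W_x$ on $\upH^*(\cB_n)$, normalized so that $\upH^0$ is trivial.

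Superscripts $n$ and $n^-$ denote centralizers, and a subscript $j\in\frac12\ZZ$ denotes the $j$-eigenspace of $\ad\,h$. Define a rational function of $q^{1/2}$ by
\[
\Gamma_{x,n}(q)=\prod_{j\ge0}\frac{\det(1-q^{j}\sigma_x\mid\frg^n_j)}{\det(1-q^{-j-1}\sigma_x\mid\frg^n_j)}.
\]
Since $n$ is distinguished, $\sigma_x$ has no nonzero fixed vector in $\frg^n_0$, so $\Gamma_{x,n}\neq0$.

Let $\mathsf G$ be the adjoint unramified quasi-split group, over a $p$-adic field with residue field $\FF_q$, whose $L$-group is $\GG\rtimes\langle\theta\rangle$. Let $\cH_W$ be the finite Hecke algebra of a hyperspecial subgroup. We identify its representations with those of $W$ by Tits deformation. We need the following known results.

\begin{theorem}\label{th:HII}
\begin{enumerate}
\item The Iwahori-spherical discrete series $\pi(x,n,\rho)$ of $\mathsf G$ are indexed by a discrete pair $(x,n)$ and an irreducible representation $\rho$ of $Z_{x,n}$ occurring in $\upH^*(\cB_n)$. The Iwahori invariants of $\pi(x,n,\rho)$, as an $\cH_W$-module, correspond to
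\[
\Ind_{W_x}^W\bigl(\sgn\otimes\Hom_{Z_{x,n}}(\rho,\upH^*(\cB_n))\bigr).
\]
\item Up to a positive factor independent of $(x,n,\rho)$, the formal degree of $\pi(x,n,\rho)$ is
\[
\frac{\dim\rho}{|Z_{x,n}|}\prod_{j\ge0}q^{\,j\dim\frg^n_j}\left|\frac{\det(1-q^{-j}\sigma_x\mid\frg^n_j)}{\det(1-q^{-j-1}\sigma_x\mid\frg^n_j)}\right|.
\]
\end{enumerate}
\end{theorem}

Part (1) is the classification of \cite{KL,Lu2}, in the form given in \cite{So}. There the module is obtained, through the reduction theorems of \cite{Lu1}, from a discrete series module of the graded Hecke algebra of $G_x$. Letting $q\to1$ in that construction gives its restriction to $\cH_W$. Part (2) is the main theorem of \cite{FOS}; the product is the absolute value of the adjoint $\gamma$-factor at $0$.

\begin{prop}\label{p:planch}
As functions of an elliptic element $w\in W$, the two expressions
\[
\sum_\chi\Deg_\chi(q)\chi(w)\qquad\text{and}\qquad\sum_{(x,n)}\frac{\Gamma_{x,n}(q)}{|Z_{x,n}|}\,(\Ind_{W_x}^WQ_n)(w)
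\]
are linearly dependent over $\CC(q^{1/2})$.
\end{prop}
\begin{proof}
It suffices to prove linear dependence over $\CC$ at every prime power $q$. The Plancherel formula \cite{Op} writes the canonical trace of the Iwahori--Hecke algebra as the sum of the discrete series characters, weighted by formal degrees, plus integrals of properly induced characters. Restrict this identity to $\cH_W$. The canonical trace becomes a nonzero multiple of $\sum\Deg_\chi(q)\chi$. The induced characters become characters induced from proper parabolic subgroups of $W$, so they vanish at $w$. Also $\sgn(w)=(-1)^r$ is constant on elliptic elements. Summing over $\rho$ in Theorem \ref{th:HII}, we are reduced to showing that the product in (2) is $\pm\Gamma_{x,n}(q)$, with a sign independent of $(x,n)$.

Each $\frg^n_j$ has a nondegenerate $\sigma_x$-invariant bilinear form. So the determinants in (2) are positive, and
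\[
q^{\,j\dim\frg^n_j}\det(1-q^{-j}\sigma_x\mid\frg^n_j)=\det(-\sigma_x\mid\frg^n_j)\det(1-q^j\sigma_x\mid\frg^n_j).
\]
The sign is therefore $\det(-\sigma_x\mid\frg^n)$. Since $\sigma_x$ preserves the symplectic form on $\frg/\frg^n$, this equals $\det(-\sigma_x\mid\frg)=\det(-\theta\mid\frg)$.
\end{proof}

\subsection{The limit at a root of unity}\label{ss:limit}
In this subsection $\nu$ is elliptic. Call a discrete pair \emph{relevant} if $x+\nu h\in\Wa x_\nu$. In that case we may replace $(x,n,h)$ by a $\Wa$-translate such that $x+\nu h=x_\nu$. Then $n\in V$ and $h\in\frl$, and we put
\begin{equation}\label{eq:mu}
\mu(x,n)=\prod_{j\ge0}\frac{(-j)^{\dim\frl^n_j}}{(j+1)^{\dim V^{n^-}_{-j}}}.
\end{equation}
Here $\frl^n_0=0$, so the numerator has no factor with $j=0$.

\begin{prop}\label{p:limit}
Substitute $q^j=e^{2\pi ij(\nu+u)}$. There is a constant $c\neq0$, depending only on $\nu$, such that $\lim_{u\to0}(2\pi iu)^k\,\Gamma_{x,n}(q)$ equals $c\,\mu(x,n)$ if $(x,n)$ is relevant, and $0$ otherwise.
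\end{prop}
\begin{proof}
Let $s=\sigma_{x+\nu h}$. As $\sigma_x$-modules, $\frg^n_j\cong\frg^{n^-}_{-j}$. Hence
\[
\Gamma_{x,n}=\prod_{j\ge0}\frac{\det(1-e^{2\pi iuj}s\mid\frg^n_j)}{\det(1-e^{-2\pi iu(j+1)}\zeta^{-1}s\mid\frg^{n^-}_{-j})}.
\]
The exact sequence $0\to\frg^n\to\frg\xrightarrow{\ad\,n}\frg\to\frg^{n^-}\to0$ intertwines $s$ on the first two terms with $\zeta^{-1}s$ on the last two. It follows that $\Gamma_{x,n}$ has a pole of order $p(s)$ at $u=0$. It also follows that the factors not vanishing at $u=0$ contribute
\[
{\det}'(1-s\mid\frg)\big/{\det}'(1-\zeta^{-1}s\mid\frg),
\]
where $\det'$ is the product of the nonzero eigenvalues. This number depends only on the conjugacy class of $s$. By Lemma \ref{l:pole}, $p(s)<k$ unless the pair is relevant. For a relevant pair, the vanishing factors are asymptotic to $(2\pi iu)^{-k}\mu(x,n)$.
\end{proof}

\begin{lemma}\label{l:nonell}
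If $w\in W$ is not elliptic, then $\sum_\chi\Deg_\chi(\zeta)\chi(w)=0$.
\end{lemma}
\begin{proof}
We may assume that $w$ lies in a proper standard parabolic subgroup $W_J$, corresponding to a $\theta$-stable parabolic subgroup $\WW_J\subset\WW$. By Harish-Chandra induction, the restriction of $\sum\Deg_\chi(q)\chi$ to $W_J$ is the analogous sum for $W_J$, multiplied by the index of the finite parabolic subgroup. Up to a power of $q$, this index is the quotient of the order polynomials of the group and of its Levi subgroup. These vanish at $\zeta$ to the order of the largest $\zeta$-eigenspace in $\WW\theta$ and in $\WW_J\theta$ respectively \cite[\S6]{Sp}. If the two orders were equal, $\WW_J\theta$ would contain a conjugate of $w_\nu$. This is impossible, since $\WW_J\theta$ fixes a nonzero vector. So the index vanishes at $\zeta$.
\end{proof}

\part{Geometry}

\section{Graded Slodowy slices}\label{s:slice}
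In this section $\nu$ is elliptic. We write $\eu$ for the Euler characteristic.

\subsection{The general fiber of a slice}
Let $(x,n)$ be a relevant pair, translated so that $x+\nu h=x_\nu$. Put $\Sigma=n+V^{n^-}\subset V$, and let $\Sigma_a$ be the fiber of $\Sigma\to\frc_\nu$ over $a$.

\begin{prop}\label{p:slice}
For general $a$ we have $\eu(\Sigma_a)=d_1\cdots d_k\,\mu(x,n)$.
\end{prop}
\begin{proof}
\emph{Step 1: a graded complex.} Consider the $L$-equivariant affine map $L\times\Sigma\to V$ sending $(g,v)$ to $\Ad(g)v$. It intertwines scaling on $V$ with the action
\[
z\cdot(g,v)=(gz^h,\ z\,\Ad(z^{-h})v)
\]
of (a double cover of) $\GG_m$. The induced action contracts $\Sigma$ to $n$. Since $V=[\frl,n]\oplus V^{n^-}$, the map is smooth at $(1,n)$, hence everywhere.

Let $\Omega^\bullet$ be the complex of global sections of the relative de Rham complex, and let $M^i$ be its cohomology groups. They form the direct image of $\cO_{L\times\Sigma}$ in the sense of $\mathcal D$-modules. So each $M^i$ is a holonomic $L$-equivariant $\mathcal D(V)$-module, graded by $\frac12\ZZ$.

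The relative tangent bundle descends to a $\GG_m$-equivariant bundle $\cT$ on $\Sigma$. Its fiber at $n$ is $\frl^n$, on which $z$ acts by $\Ad(z^{-h})$. Hence for any finite-dimensional $L$-module $E$ there is a graded isomorphism
\begin{equation}\label{eq:isot}
(\Omega^i\otimes E)^L\cong\CC[\Sigma]\otimes\wedge^i(\frl^n)^*\otimes E,
\end{equation}
where $E$ is graded by $h$. In particular, the grading on each $L$-isotypic component of $M^i$ is bounded below. Taking $E$ trivial, we find the Hilbert series
\begin{equation}\label{eq:hilb}
\sum_i(-1)^i\,\mathrm{Hilb}\bigl((M^i)^L\bigr)=\prod_{j\ge0}\frac{(1-z^{-j})^{\dim\frl^n_j}}{(1-z^{j+1})^{\dim V^{n^-}_{-j}}}.
\end{equation}

\emph{Step 2: $(M^i)^L$ is finitely generated over $\CC[\frc_\nu]$.} Write $M=M^i$, and identify $V^*$ with the $\zeta^{-1}$-eigenspace of $\sigma_{x_\nu}$. An $L$-invariant constant coefficient operator without constant term preserves isotypic components and lowers degrees. So it acts locally nilpotently on $M$. Choose a finite-dimensional $L$-stable generating subspace of $M$, and filter $M$ by the order of differential operators. Then $\gr M$ is a finitely generated $\CC[V\times V^*]$-module. By equivariance and the local nilpotence just noted, it is supported on
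\[
\mathcal N=\{(v,v')\in V\times V^*:[v,v']=0,\ v'\text{ nilpotent}\}.
\]
Hence $\gr(M^L)=(\gr M)^L$ is a finitely generated $\CC[V\times V^*]^L$-module supported on $\mathcal N\git L$.

It is now enough to show that $\mathcal N\git L\to\frc_\nu$ is finite. By the graded Nakayama lemma, we must show that if $(v,v')\in\mathcal N$ and $v$ is nilpotent, then $0$ lies in the closure of the $L$-orbit of $(v,v')$. The elements $v,v'$ generate a unipotent subgroup stable under $\sigma_{x_\nu}$. By the Borel--Tits theorem, it lies in the unipotent radical of a $\sigma_{x_\nu}$-stable parabolic subgroup of $\GG$. Such a parabolic is defined by a cocharacter of $L$, and this cocharacter contracts $(v,v')$ to $0$.

\emph{Step 3: ranks.} By Step 2, the alternating sum of the ranks of the $(M^i)^L$ over $\CC[\frc_\nu]$ is obtained by multiplying \eqref{eq:hilb} by $\prod(1-z^{d_i})$ and letting $z\to1$. Since $\dim V^{n^-}-\dim\frl^n=\dim V-\dim\frl=k$, the result is $d_1\cdots d_k\,\mu(x,n)$.

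Over $\frc_\nu^{\rs}$, the group $L$ acts transitively on the fibers of $V\to\frc_\nu$ with finite stabilizers. So there $\cT$ is the relative tangent bundle of $\Sigma\to\frc_\nu$, and $(\Omega^\bullet)^L$ is the relative de Rham complex of this smooth affine map. Hence the same alternating sum equals $\eu(\Sigma_a)$ for general $a$.
\end{proof}

\subsection{Traces of elliptic elements}
Every elliptic element of $\Wa$ fixes a unique point, which is a vertex. So the next theorem covers all of them up to conjugacy.

\begin{theorem}\label{th:trace}
Let $x$ be a vertex of $A_0$ and let $w\in W_x$ be elliptic. Then
\[
\str(w\mid\cE)=|S|\,d_1\cdots d_k\sum_{n:\ (x,n)\ \mathrm{relevant}}\frac{\mu(x,n)}{|Z_{x,n}|}\,Q_n(w).
\]
\end{theorem}
\begin{proof}
The left side does not depend on $a$, so we take $a$ general. Let $\Sp_{x,a}$ be the affine Springer fiber of type $\bP_x$. For a nilpotent class $n$ in $\Lie G_x$, let $\Sp^n_{x,a}$ be the locus where the reduction of $\Ad(g^{-1})\gamma$ lies in that class. These loci partition $\Sp_{x,a}$, because $\nu>0$.

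As a $W_x$-module, $\upH^*(\Sp_a)$ is the cohomology of $\Sp_{x,a}$ with coefficients in the pullback of the Springer sheaf of $G_x$. The Euler characteristic of a local system is its rank times that of the base. Applying this to each isotypic part gives
\[
\str(w\mid\cE)=\sum_nQ_n(w)\,\eu(\Sp^n_{x,a}),
\]
where $n$ runs over all nilpotent classes. If $n$ is not distinguished, $Q_n$ is induced from a proper parabolic subgroup of $W_x$ \cite{Lu3}, so $Q_n(w)=0$.

Let $n$ be distinguished. We may replace $\Sp^n_{x,a}$ by its $\Gnu$-fixed locus. The pieces $\Hess_{vx}$ of $\Sp_{x,a}^{\Gnu}$, $v\in\Wa$, are indexed by the points $y=v^{-1}x_\nu$ modulo $W_x$. On such a piece the reduction $n'$ satisfies $[y-x,n']=\nu n'$. If $n'$ is distinguished, this forces $2(y-x)/\nu$ to be the neutral element of a triple through $n'$. So there are no fixed points unless $(x,n)$ is relevant, and then exactly one piece contributes.

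Translate so that $x+\nu h=x_\nu$. An affine root $\alpha$ with linear part $\bar\alpha$ satisfies $\alpha(x)=\alpha(x_\nu)-\nu\bar\alpha(h)$. So the parabolic subgroup and the subspace defining $\Hess_x$ are $L_{\le0}$ and $V_{\le1}$, for the grading by $h$. The reduction is the component in $V_1$. The class of $n$ meets $V_1$ in the open $L_0$-orbit, whose stabilizer is $Z_{x,n}$. The fixed locus of $\Sp^n_{x,a}$ is therefore
\[
\{g\in L:\Ad(g^{-1})\gamma\in n+V_{<1}\}\big/(Z_{x,n}\ltimes L_{<0}).
\]
The action map $L_{<0}\times\Sigma\to n+V_{<1}$ is an isomorphism. Indeed, it is equivariant for contracting $\GG_m$-actions, and its differential at $(1,n)$ is bijective. So the fixed locus is the quotient of $\{g\in L:\Ad(g^{-1})\gamma\in\Sigma\}$ by a free action of $Z_{x,n}$. This last set is an $S$-torsor over $\Sigma_a$. Hence $\eu(\Sp^n_{x,a})=|S|\eu(\Sigma_a)/|Z_{x,n}|$, and Proposition \ref{p:slice} finishes the proof.
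\end{proof}

\section{The Hitchin fibration}\label{s:Hit}
In this section $\nu$ is elliptic.

\subsection{Recollections}\label{ss:rec}
We apply the constructions of \cite[\S6]{OY}, which are made for quasi-split groups, to the adjoint group $G^{\ad}$. Let $m$ be the least common multiple of $e$ and the denominator of $\nu$. Let $X$ be the weighted projective line $\PP(m,1)$, with orbifold point $\infty$ and $\deg\omega_X=-1-1/m$. Let $\cL=\cO_X(\nu)$. We consider $\cL$-valued Higgs bundles $(\mathcal F,\varphi)$ on $X$ with Iwahori structure at $0$.

The Hitchin base $\cA$ contains $\frc_\nu$, and evaluation at $\infty$ is a retraction $b\mapsto b_\infty$ onto it. Let $\cU\subset\cA$ be the preimage of $\frc_\nu^{\rs}$. For $b\in\cU$ the local monodromy at $\infty$ is generated by a conjugate of $w_\nu$, so $\cU$ lies in the elliptic locus. Let $f:\cM\to\cU$ be the Hitchin fibration. We use the following results of \cite{OY}.
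\begin{itemize}
\item $\cM$ is a smooth Deligne--Mumford stack and $f$ is proper \cite[Proposition 6.3.7]{OY}.
\item Gluing with the Kostant Higgs bundle gives a homeomorphism $[\Sp^{\ad}_a/\widetilde S]\cong\cM_a$ \cite[Proposition 6.6.3]{OY}. Here $\Sp_a^{\ad}$ is the affine Springer fiber of $G^{\ad}$ and $\widetilde S\cong(\TT^{\ad})^{w_\nu}$.
\item The graded Cherednik algebra acts on $f_*\CC$ in the $\Gnu$-equivariant derived category. This action is compatible with the identification of the stalk at $a$ with
\[
\upH^*_{\Gnu}(\Sp_a^{\ad})^{\widetilde S}=\upH^*_{\Gnu}(\Sp_a)^S
\]
\cite[Theorem 7.3.7, Proposition 7.4.1]{OY}.
\end{itemize}

Let $\cM^\sharp$ classify points of $\cM$, over $b\in\cU$, together with an isomorphism between the fiber of $(\mathcal F,\varphi)$ at $\infty$ and the fiber of the Kostant Higgs bundle of $b_\infty$. Such isomorphisms exist because $\upH^1(\mu_m,\TT^{\ad})=0$ for the elliptic action. Thus $\cM^\sharp\to\cM$ is a torsor under the finite \'etale group scheme over $\cU$ with fibers $\widetilde S$. We write $S_b$ for the subgroup of the fiber at $b$ coming from $S$.

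The map $f^\sharp:\cM^\sharp\to\cU$ is proper, and the gluing map lifts to a homeomorphism $\Sp_a^{\ad}\cong\cM^\sharp_a$. The extra structure lives at $\infty$, while the Springer action is defined at $0$. So $\Wa$ acts on $f^\sharp_*\CC$, commuting with the deck transformations.

\subsection{The residue map}
Let $\bI$ be the Iwahori subgroup and $\bI^+$ its pro-unipotent radical. The image of $\varphi$ in $\Lie\bI/\Lie\bI^+=\fra$ defines a map $\res:\cM^\sharp\to\fra$. Its composition with $\fra\to\fra\git W$ is the value $b(0)$. Let $\cU^\circ\subset\cU$ be the open set where $b(0)$ is regular.

\begin{lemma}\label{l:supp}
A direct summand of $f^\sharp_*\CC$ that vanishes on $\cU^\circ$ is zero.
\end{lemma}
\begin{proof}
We first show that $\res$ is smooth. The cokernel of its differential embeds in the second hypercohomology group of the complex
\[
\Ad_\bI(\mathcal F)\xrightarrow{\ \ad\,\varphi\ }\Ad_{\bI^+}(\mathcal F)\otimes\cL
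\]
in degrees $0$ and $1$. The dual lattice of $\Lie\bI^+$ under the Killing form is $t^{-1}\Lie\bI$. By Serre duality, this group is dual to the space of sections of $\Ad_\bI(\mathcal F)\otimes\cL^{-1}\otimes\omega_X(0)$ that commute with $\varphi$. The line bundle $\cL^{-1}\otimes\omega_X(0)$ has degree $-\nu-1/m<0$. So all invariant polynomials of such a section vanish, and it is nilpotent. It is also generically semisimple, since $\varphi$ is generically regular semisimple. So it is zero.

Now let $\tilde f=(f^\sharp,\res):\cM^\sharp\to\cU\times\fra$. It is proper, and its image is finite over $\cU$. For each relative root $\alpha$, the function $\alpha\circ\res$ is smooth. So $\tilde f_*\CC$ has no vanishing cycles with respect to $\alpha$. By the decomposition theorem it is a direct sum of shifted simple perverse sheaves, and none of them can be supported on $\{\alpha=0\}$. Hence the support of each one meets the preimage of $\cU^\circ$. Finite direct image commutes with intermediate extension. So the support of every simple summand of $f^\sharp_*\CC$ meets $\cU^\circ$.
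\end{proof}

\begin{lemma}\label{l:homotopy}
For $b\in\cU^\circ$, the lattice $\Lambda$ acts on $\upH^*(\cM^\sharp_b)$ through a finite quotient. Its invariants are the $S_b$-invariants.
\end{lemma}
\begin{proof}
Let $J_b$ be the regular centralizer group scheme over $X$ \cite[\S6.3.6]{OY}. The Picard stack $\cP^\sharp_b$ of $J_b$-torsors trivialized at $\infty$ acts on $\cM^\sharp_b$. Changing the trivialization of the trivial torsor gives the deck transformations.

Since $b(0)$ is regular, the Higgs field near $0$ is conjugate to an element of the maximally split Cartan subalgebra with regular reduction. Its affine Springer fiber is the extended affine Weyl group, a discrete set. The local Picard group $X_*(\TT^{\ad})_\theta$ acts on it by left translations, and the Springer action is by right translations. So on each of the open and closed substacks of $\cM^\sharp_b$ where $\res$ is constant, $\Lambda$ acts through an isomorphism onto the subgroup $\Lambda_b=X_*(\TT)_\theta$ of the local Picard group. It remains to show that $\Lambda_b$ and $S_b$ have the same image in the automorphism group of $\upH^*(\cM^\sharp_b)$.

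Let $X^\circ\subset X$ be the open set where $b$ is regular semisimple. It contains $0$ and $\infty$. Let $Y\to X^\circ$ be the cameral cover, pulled back along the $\mu_m$-cover $\PP^1\to X$. It is a smooth curve with an action of $\WW\rtimes\mu_m$. Over $X^\circ$, the group $J_b$ is the fiberwise neutral component of the invariants of $\WW\rtimes\mu_m$ in $\Res_{Y/X^\circ}\TT^{\ad}$. So there is a norm map from this Weil restriction to $J_b$.

For $\lambda\in X_*(\TT)$ and $p\in Y$, let $\cQ(\lambda,p)$ be the norm of the $\TT^{\ad}$-torsor $\lambda(\cO_Y(p))$. It is trivialized away from the image of $p$. So it extends to $X$, and it defines a point of $\cP^\sharp_b$ when $p$ does not lie over $\infty$.

Let $p_\infty$ lie over $\infty$. Its stabilizer is cyclic of order $m$ and acts on $\TT$ through an elliptic element. Choose a local coordinate $y$ at $p_\infty$ on which the stabilizer acts linearly, and put $\varpi=e^{2\pi i/m}$. For a suitable generator $w$ of the stabilizer, and $p$ near $p_\infty$, a local section of $\cQ(\lambda,p)$ near $p_\infty$ is
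\[
\prod_{j=0}^{m-1}(w^j\lambda)\bigl(\varpi^jy-y(p)\bigr)^{-1}.
\]
We have $\sum_jw^j\lambda=0$. So for $p\neq p_\infty$ this section takes the value $1$ at $y=0$, and it extends the trivialization at $\infty$ across $p=p_\infty$. For $p=p_\infty$ it is the constant
\[
\prod_j(w^j\lambda)(\varpi^{-j})=\exp\bigl(2\pi i(1-w)^{-1}\lambda\bigr).
\]
Thus $p\mapsto\cQ(\lambda,p)$ is a morphism $Y\to\cP^\sharp_b$. As $\lambda$ varies, its value at $p_\infty$ runs through all of $S_b$.

Choose a point $p_0$ over $0$ in the connected component of $p_\infty$. Then $\cQ(\lambda,p_0)$ comes from the norm of $\lambda(t^{-1/m})$, whose class in the local Picard group is $-\lambda$. As $\lambda$ varies, it runs through all of $\Lambda_b$. Finally, $\cQ(\lambda,p_0)$ and $\cQ(\lambda,p_\infty)$ lie in a connected family, so they act in the same way on cohomology.
\end{proof}

\begin{prop}\label{p:stable}
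\begin{enumerate}
\item $\cE^S$ is the largest subspace of $\cE$ on which $\Lambda$ acts unipotently.
\item $\Lambda$ acts trivially on the perverse cohomology sheaves of $f_*\CC$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The finite-dimensional algebra $\End(f^\sharp_*\CC)$ contains two commuting idempotents. One is the average $\mathbf e_S$ over the groups $S_b$. The other is the projection $\mathbf e_1$ onto the summand where $\Lambda$ acts unipotently. By Lemma \ref{l:homotopy} they agree on all stalks over $\cU^\circ$. By Lemma \ref{l:supp}, $\mathbf e_S(1-\mathbf e_1)=\mathbf e_1(1-\mathbf e_S)=0$. Taking the stalk at $a$ gives the assertion for $\upH^*(\Sp_a^{\ad})$, hence for its summand $\upH^*(\Sp_a)$. The latter is an associated graded of $\cE$.

(2) The complex $f_*\CC$ is a summand of the image of $\mathbf e_S$. By Lemma \ref{l:homotopy}, $t_\lambda$ acts trivially on its stalks over $\cU^\circ$. The perverse filtration splits, so $t_\lambda$ also acts trivially on the stalks of each perverse cohomology sheaf over $\cU^\circ$. These sheaves are semisimple. So the image of $t_\lambda-1$ on each of them is a direct summand that vanishes on $\cU^\circ$, and it is zero by Lemma \ref{l:supp}.
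\end{proof}

\part{Representations}

\section{Geometric modules of the graded Cherednik algebra}\label{s:Hgr}
In this section $\nu>0$ is any admissible slope.

\subsection{The generators}
Let $1_A$ be the projection of $\cE$ onto $\cE_A$. If $A=vA_0$, then $\xi\in\fra^*$ acts on $\cE_A$ by the scalar $\xi(v^{-1}x_\nu)$ plus the first Chern class of a line bundle. The points $v^{-1}x_\nu$ are distinct for distinct $W_\nu$-orbits of alcoves.

The reflection $s_i$ acts fiberwise over the affine Springer fiber of the $i$-th minimal parahoric. So it maps $\cE_A$ into $\cE_A+\cE_{A'}$, where $A'$ is the neighbor of $A$ across its face of type $i$. Hence every element of $\Hgr$ acts by a matrix with finitely many nonzero blocks in each row and column, and the action extends to $\widehat\cE$. The unit of $\widehat\cE$ is $\Wa$-invariant. It defines a module map $\Sym(\fra^*)\to\widehat\cE$, whose image is $R_a$.

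Let $\cR\subset\End(\cE)$ be the algebra generated by $\Hgr$ and the $1_A$. On any finite set of summands, each projection $1_{A'}$ agrees with a polynomial in $\fra^*$. Replacing the projections in a word one at a time from the left, we get
\begin{equation}\label{eq:row}
1_A\,\cR=1_A\,\Hgr .
\end{equation}

\begin{lemma}\label{l:psi}
Let $A,A'$ be alcoves with a common face $\frf$ of codimension one. Let $p_A:\Hess_A\to\Hess_\frf$ and $p_{A'}:\Hess_{A'}\to\Hess_\frf$ be the projections. Then $p_{A'}^*p_{A*}:\cE_A\to\cE_{A'}$ lies in $\cR$.
\end{lemma}
\begin{proof}
Let $i$ be the type of $\frf$. By Springer theory in semisimple rank one, $1+s_i=p^*p_*$. Here $p$ is the projection to the parahoric affine Springer fiber, and $p_*$ comes from the trace map of the Grothendieck resolution. That resolution is the zero locus, in a $\PP^1$-bundle, of a section of a line bundle with equivariant Chern class $-(\alpha_i+\nu)$. The relative tangent bundle has class $-\alpha_i$. The map $p_*$ is the Gysin map of this divisor followed by integration along the $\PP^1$-bundle.

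We compute $p_*$ over $\Hess_\frf$ by localization. If $\alpha_i$ is nilpotent on $\cE_A$, then $p_A$ is the $\PP^1$-bundle itself and the section vanishes identically. Otherwise $\Hess_A$ lies in one of the two fixed sections. It is the transverse zero locus there if $\alpha_i+\nu$ is nilpotent on $\cE_A$, and the whole section if not. In all cases
\[
1_{A'}(1+s_i)1_A=\pm\,p_{A'}^*p_{A*}\circ\varepsilon,
\]
where $\varepsilon$ is obtained from $(\alpha_i+\nu)/\alpha_i$ by omitting any factor that is nilpotent on $\cE_A$. The operator $\varepsilon$ is invertible on $\cE_A$, and its inverse is given by a polynomial in $\fra^*$.
\end{proof}

\subsection{The double centralizer property}

\begin{prop}\label{p:double}
For all alcoves $A,A'$ we have $1_{A'}\cR1_A=\Hom_\Pi(\cE_A,\cE_{A'})$.
\end{prop}
\begin{proof}
Since $\cR$ commutes with $\Pi$, one inclusion is clear. Let $K_A$ be the direct image of the constant sheaf under $\widetilde V_A\to V$. It is a direct sum of shifted simple $L$-equivariant perverse sheaves, and it is lisse on $V^{\rs}$. So taking stalks at $\gamma$ gives a surjection
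\[
\upH^{\mathrm{BM},L}_*(\cZ)=\Ext^*_L(K_A,K_{A'})\longrightarrow\Hom_\Pi(\cE_A,\cE_{A'}),\qquad\cZ=\widetilde V_{A'}\times_V\widetilde V_A .
\]
Partition $\cZ$ according to the relative position of two Borel subgroups of $L$. The pieces are
\[
\cZ_v=L\times^{L_{vA'}\cap L_A}(V_{vA'}\cap V_A)\qquad(v\in W_\nu).
\]
The equivariant Borel--Moore homology of $\cZ_v$ is generated by its fundamental class under the Chern classes from $\widetilde V_A$. These Chern classes act on $\cE_A$ by elements of $\cR$. By induction on the Bruhat order, it is enough to find for each $v$ a class with three properties: it is supported over the closure of the corresponding orbit, it restricts to $[\cZ_v]$, and it acts by an element of $\cR$.

Take a minimal gallery $A=A^{(0)},\dots,A^{(l)}=vA'$, with common faces $\frf_1,\dots,\frf_l$. Convolve the fundamental classes of the correspondences $\widetilde V_{A^{(j)}}\times_{\widetilde V_{\frf_j}}\widetilde V_{A^{(j-1)}}$. By Lemma \ref{l:psi} the result acts by an element of $\cR$.

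The gallery crosses each wall at most once. So the walls through $x_\nu$ that it crosses give a reduced word in $W_\nu$. The class is therefore supported over the required orbit closure, and the associated Bott--Samelson map is an isomorphism over the orbit. For the same reason, each root space of $V$ enters or leaves the sequence $V_{A^{(j)}}$ at most once. Hence over the orbit the intersection is transverse, with fiber $\bigcap_jV_{A^{(j)}}=V_A\cap V_{vA'}$. So the class restricts to $[\cZ_v]$.
\end{proof}

\begin{cor}\label{c:double}
Let $\nu$ be elliptic, and write $\cE=\bigoplus_DM_D\otimes D$ with $D$ running over the irreducible $\Pi$-modules occurring in $\cE$. Then the $M_D$ are simple and pairwise non-isomorphic $\Hgr$-modules, and each $D$ occurs in only one parity.
\end{cor}
\begin{proof}
Since $\cE$ is finite-dimensional, $\cR$ is the image of $\Hgr$. By Proposition \ref{p:double} it equals $\End_\Pi(\cE)$, which gives the first claim. The parity operator commutes with both $\Pi$ and $\Hgr$. So it is central in $\End_\Pi(\cE)$, and acts by a scalar on each isotypic component.
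\end{proof}

\section{Geometric modules of the rational Cherednik algebra}\label{s:Hrat}

\subsection{Proof of Theorem \ref{th:A}}
Let $I\subset\Sym(\fra^*)$ be a proper $\Hgr$-submodule. We claim that $I$ maps to zero in $\widehat\cE$. Suppose $\phi\in I$ has a nonzero component $\phi_A\in\cE_A$. This component is $\Pi$-invariant. The variety $\Hess_{A_0}$ contains the base point of $\Fl$, so the unit $1\in\cE_{A_0}$ is a nonzero invariant vector. By semisimplicity, some $\Pi$-equivariant map $\cE_A\to\cE_{A_0}$ sends $\phi_A$ to $1$. By Proposition \ref{p:double} and \eqref{eq:row}, there is $g\in\Hgr$ such that $g\phi$ has component $1$ in $\cE_{A_0}$. Restricting to the base point gives $(g\phi)(x_\nu)=1$. This contradicts Lemma \ref{l:eval}.

So $R_a$ is the unique simple quotient of $\Sym(\fra^*)$. By \S\ref{ss:pol}, $R_a^{\rat}\cong\frL_\nu(\triv)$, and the Chern filtration corresponds to the filtration by degree on this graded module. Hence $\Gr^CR_a\cong\frL_\nu(\triv)$. \qed

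\subsection{Proof of Theorem \ref{th:B}}
Part (1) is Proposition \ref{p:stable}(1).

The perverse truncations of $f_*\CC$ are direct summands in the $\Gnu$-equivariant derived category, by the decomposition theorem \cite{Sun}. Their stalks at $a$ define a filtration $P$ of $\upH^*_{\Gnu}(\Sp_a)^S$ by graded $\CC[\ep]$-direct summands. We index it so that the unit lies in $P_{\le0}$ but not in $P_{\le-1}$. The cohomology sheaves of $f_*\CC$ are local systems on $\frc_\nu^{\rs}$, hence so are those of its summands. So $P$ is $B$-stable.

The group $\Wa$ preserves $P$, and $t_\lambda-1$ lowers it by one by Proposition \ref{p:stable}(2). Let $\omega$ be the equivariant Chern class of the determinant line bundle (the element $\Lambda_{\mathrm{can}}$ of \cite{OY}). It acts by a morphism of degree $2$, so it raises $P$ by at most two. The relations of the graded Cherednik algebra give
\[
[t_\lambda-1,\omega]\in-\lambda^*t_\lambda+\ep\,\CC[\Wa],
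\]
where $\lambda^*\in\fra^*$ corresponds to $\lambda$ under the Killing form; see the end of the proof of \cite[Proposition 4.3.1]{OY}. The left side raises $P$ by at most one. Hence so does $\lambda^*$, and these elements span $\fra^*$.

These are all the hypotheses of \cite[Proposition 4.3.1]{OY}, which now gives a bigraded action on $\Gr^P$ commuting with $B$. The central quadratic element $B_{\mathrm{KM}}$ of \cite{OY} acts on cohomology by a multiple of $\ep^2$ \cite[Theorem 7.1.5]{OY}. So it acts by zero on $\Gr^P$, and the action factors through the bigraded algebra with central charge $\nu$.

Now put $\ep=1$. Then $P$ is a good filtration on $\cE^S$. It is $B$-stable, so it is induced by good filtrations on the modules $M_D$ of Corollary \ref{c:double} with $D$ trivial on $S$. By Lemma \ref{l:good}, $\frL_D:=\Gr^PM_D\cong M_D^{\rat}$. Together with Corollary \ref{c:double} and Theorem \ref{th:A}, this proves (3).

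On $R_a=\cE^{S\rtimes B}$ the filtrations $P$ and $C$ are both good, and the unit has degree exactly $0$ in both. By Lemma \ref{l:good} they coincide. Before specialization, both consist of saturated graded $\CC[\ep]$-submodules (for $C$ this is part of \cite[Definition 8.2.1]{OY}). So they coincide there as well. The two actions are given by the same symbols, and (2) follows. \qed

\subsection{Proof of Theorem \ref{th:C}}
Write the left side as $\sum a_\chi[\frM_\nu(\chi)]$, and put $\Psi=\sum a_\chi\chi$. By Lemma \ref{l:class},
\[
\Psi(w)=\det(1-w)\str(w\mid\cE^S).
\]
In particular $\Psi$ vanishes on non-elliptic elements.

Let $w\in W$ be elliptic. Decompose $\cE$ into generalized eigenspaces $\cE_\kappa$ for the characters $\kappa$ of $\Lambda$. Then
\[
\str(t_\lambda w\mid\cE)=\sum_{w\kappa=\kappa}\kappa(\lambda)\str(w\mid\cE_\kappa).
\]
The $w$-fixed $\kappa$ are the characters of $\Lambda/(1-w)\Lambda$, a group of order $\det(1-w)$. The eigenspace of the trivial character is $\cE^S$, by Theorem \ref{th:B}(1). Therefore
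\[
\Psi(w)=\sum_{\lambda\in\Lambda/(1-w)\Lambda}\str(t_\lambda w\mid\cE).
\]
Sending $t_\lambda w$ to its fixed point identifies $\Lambda/(1-w)\Lambda$ with the set of $w$-fixed points of $\fra_\RR/\Lambda$. Each of these lies in the $W$-orbit $W/W_x$ of a unique vertex $x$ of $A_0$. So the last sum is the value at $w$ of $\sum_x\Ind_{W_x}^W(\str|_{W_x})$. By Theorem \ref{th:trace},
\[
\Psi(w)=|S|\,d_1\cdots d_k\sum_{(x,n)\ \mathrm{relevant}}\frac{\mu(x,n)}{|Z_{x,n}|}\,(\Ind_{W_x}^WQ_n)(w).
\]

By Proposition \ref{p:limit}, this is a nonzero constant times the limit as $u\to0$ of $(2\pi iu)^k$ times the second expression in Proposition \ref{p:planch}. Linear dependence passes to the limit. So $\Psi$ and $\sum\Deg_\chi(\zeta)\chi$ are linearly dependent on elliptic elements. By Lemma \ref{l:nonell} they are linearly dependent on all of $W$.

It remains to compare the coefficients of the trivial character. We have $N_{\triv}>N_\chi$ for all $\chi\neq\triv$, so $\frM_\nu(\triv)$ has the smallest lowest weight of all standard modules. Hence $\frL_\nu(\triv)$ is the only simple module whose class involves $[\frM_\nu(\triv)]$, and it does so with coefficient $1$. By Theorem \ref{th:B}(3), it occurs exactly once, in the even part. So $a_{\triv}=1=\Deg_{\triv}(\zeta)$, and the two class functions are equal. \qed

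\begin{proof}[Proof of Corollary \ref{c:D}]
The first claim follows from Theorems \ref{th:B}(3) and \ref{th:C}. For the second, Theorem \ref{th:C} gives
\[
\str\bigl(e^{-z(\bh-r/2)}\mid\Gr^P\cE^S\bigr)=(1-e^{-z})^{-r}\sum_\chi\Deg_\chi(\zeta)\chi(1)e^{z\nu N_\chi}.
\]
The left side is regular at $z=0$. Taking the value there gives \eqref{eq:euler}.
\end{proof}

\section{Examples}\label{s:ex}

\subsection{Type ${}^2\!A_2$, $\nu=1/2$}
Here $|S|=4$ and $(d_1,d_2)=(2,3)$. There are two discrete pairs, and both are relevant. The first has $G_x=\mathrm{SO}_3$, $|Z_{x,n}|=1$ and $\mu=1/6$. The second has $G_x=\mathrm{SL}_2$, $|Z_{x,n}|=2$ and $\mu=-1/6$. By Theorem \ref{th:trace}, the two simple reflections have traces $4$ and $-2$ on $\cE$. Their average $1$ is the trace of the reflection on $\cE^S$, the three-dimensional module found in \cite[\S9.2]{OY}.

\subsection{Non-split groups of rank two}
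For a dihedral group, $N_\chi=0$ when $\chi$ is two-dimensional. The four linear characters have $N_\chi=\pm N_1$ and $\pm N_2$, where $N_1=N_{\triv}$. In the cases below $\Deg_{\sgn}(\zeta)=1$, and the two remaining linear characters have the same value $\delta=\Deg_\chi(\zeta)$. So the right side of \eqref{eq:euler} is $\nu^2(N_1^2+\delta N_2^2)$. The last column lists the dimensions of the $B$-invariants and of their complement in $\cE^S$, with signs given by parity, as computed from the Hessenberg varieties in \cite[\S9]{OY}.
\[
\begin{array}{c|c|c|c|c|c|c}
G&\nu&N_1&N_2&\delta&\nu^2(N_1^2+\delta N_2^2)&\text{\cite{OY}}\\ \hline
{}^2\!A_3&1/2&6&2&-3&6&8-2\\
{}^2\!A_4&1/2&10&2&5&30&25+5\\
{}^3\!D_4&1/6&12&6&2&6&4+2\\
{}^3\!D_4&1/3&12&6&-2&8&16-8
\end{array}
\]
In each case exactly one nontrivial representation of $B$ occurs, and $\Hrat$ has exactly one finite-dimensional simple module besides $\frL_\nu(\triv)$. Theorem \ref{th:B}(3) therefore gives the four decompositions predicted in \cite[\S\S9.4, 9.5, 9.8, 9.9]{OY}.

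\end{document}
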